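# A foliation of the 5-sphere by complex surfaces with a finite-dimensional moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth codimension-one foliation of $\mathbb S^5$ by complex surfaces and classify all the integrable almost CR-structures it carries, up to isomorphisms which are smooth away from the compact leaves. They are determined by four periods of the three compact leaves, and they form a coarse moduli space made of two conjugate copies of $\mathbb H^4$. Meersseman and Verjovsky stated a theorem of this kind for a foliation which later turned out to live on another manifold. We show that the moduli of that foliation are infinite-dimensional, both in their sense and in ours.

## 0. Introduction

In [M-V1], Meersseman and Verjovsky described a foliation by complex surfaces with two compact leaves, on a manifold presented as $\mathbb S^5$. The main result of [M-V2] (Theorems B, C and D there) asserts that a complex structure on this fixed smooth foliation is determined by the compact leaves, and that the moduli space is $\mathbb C^3$. They later explained in [M-V3] that the underlying manifold is a bundle $Z$ over the circle. The same holds for the variant of Deschamps [Ds]. So the question remains whether the sphere has a foliation whose complex structures depend on finitely many parameters.

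We prove three things.

1. There is a foliation $\mathcal F$ of the standard $\mathbb S^5$ with three compact leaves on which *every* complex structure is determined by the compact leaves (Theorems A and B). The isomorphisms we obtain are *piecewise*: they are biholomorphic on each leaf, and smooth on the complement of the compact leaves.

2. The resulting moduli space is $\mathbb H^4\sqcup\overline{\mathbb H}^4$. It is a coarse moduli space, and each point has an explicit model (Theorem C).

3. The statement of [M-V2] fails even on $Z$. That foliation has infinite-dimensional moduli with fixed compact leaves, already for the weakest equivalence. Moreover, "piecewise" cannot be dropped in (1) (Theorem D).

The plan of compactifying the open leaves and then using the classification of surfaces comes from [M-V2]. We do not use the Compactification Lemma of that paper. Its proof needs estimates in a metric of the compactified leaf, while a smooth foliation only gives estimates in a periodic metric, with no useful rate. Sections 3 and 4 prove two substitutes which need no rate. The first fills a pseudoconcave end in dimension two; other filling criteria are in [M-D] and [B-L]. The second adapts to non-Kähler surfaces the method of Napier and Ramachandran [N-R] for manifolds with three ends. Moduli of other Levi-flat structures are studied in [M-N-V] and [Me].

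## 1. Preliminaries

Smooth means $C^\infty$. Our notation is as follows.

(i) $\mathbb H$ and $\overline{\mathbb H}$ are the upper and lower half-planes, and $\mathbf e(u)=\exp(2\pi iu)$.

(ii) $B=\mathbb C\setminus\{0,1\}$. The index $j=1,2,3$ labels the punctures $0,1,\infty$.

(iii) $A$ denotes a constant which may change from line to line.

### 1.1. Equivalences

A *complex structure* on a foliation $(M,\mathcal F)$ is a smooth operator $J$ on $T\mathcal F$ which is an integrable almost complex structure on each leaf.

**Definition.** A *leafwise equivalence* from $J$ to $J'$ is a bijection of $M$ which maps each leaf $(L,J)$ biholomorphically onto $(L,J')$. It is *piecewise* if it is a diffeomorphism of the complement of the compact leaves. It is *strong* if it is a diffeomorphism of $M$. It is *marked* if it is homotopic to the identity on each compact leaf.

We write $\mathcal M(M,\mathcal F)$ for the set of marked piecewise classes. The set $\mathcal C(M,\mathcal F)$ of strong classes is the one considered in [M-V2].

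### 1.2. Collars

Let $L$ be a compact complex surface and let $s^\pm:L\to\mathbb R/\mathbb Z$ be submersions with connected fibers. Each defines a cyclic covering $L^\pm$, with a function $s=s^\pm$ and a deck generator $T$ such that $s\circ T=s+1$. We foliate $L\times(-\epsilon,\epsilon)$ by
$$dt\pm t^2e^{-1/|t|}\,ds^\pm=0\qquad\text{on }\{\pm t\ge0\}.$$
This foliation is smooth. Its leaves project to $L$ by local diffeomorphisms, so it inherits a complex structure. Putting $\theta=e^{1/|t|}-s$ identifies each open half of the collar with
$$\{(x,\theta)\in L^\pm\times\mathbb R\mid s(x)+\theta>e^{1/\epsilon}\}\big/\,(x,\theta)\sim(Tx,\theta-1).\tag1$$
The leaves are the level sets of $\theta$, with the complex structure of $L^\pm$.

Now let $J$ be *any* complex structure on this foliation, and let $J_0=J|_L$. On the leaf $\theta$, the operator $J$ is evaluated at $|t|=1/\log(s+\theta)$. Hence, in a $T$-invariant metric, $J-J_0$ tends to $0$ with all its derivatives as $s\to\infty$. We then say that the end of the leaf is *modelled on* $(L^\pm,J_0)$. All derivatives involving $\theta$ are bounded too.

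### 1.3. Families of kernels

**Lemma 1.** *Let $D_\theta$ be a smooth family of bounded operators between Hilbert spaces. If the ranges are closed and the kernels have constant finite dimension, then the kernels form a smooth vector bundle.*

*Proof.* The point $0$ is isolated from the rest of the spectrum of $D_{\theta_0}^*D_{\theta_0}$. For $\theta$ near $\theta_0$, the spectral projector of $D_\theta^*D_\theta$ associated with a small disk around $0$ is smooth and has constant rank. Its image contains $\ker D_\theta$, hence equals it. $\square$

## 2. A foliation of $\mathbb S^5$ by complex surfaces

Fix parameters $(\beta,\alpha_1,\alpha_2,\alpha_3)\in\mathbb H^4$.

### 2.1. The central part and the compact leaves

Let $\Lambda=\mathbb Z+\beta\mathbb Z$ and $E=\mathbb C/\Lambda$. Put $f_1=1$, $f_2=\beta$ and $f_3=-1-\beta$. The formula
$$h(z,w)=\Big(z,\;w+\frac{f_1\log z+f_2\log(1-z)}{2\pi i}\Big)$$
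defines an automorphism of $B\times E$. The *central part* is
$$U_0=(B\times E\times\mathbb R)\big/\,(p,\theta)\sim(h(p),\theta-1).$$
At the $j$-th puncture we use the coordinate $\zeta=z$, $1-z$ or $1/z$. There $h$ adds $f_j\log\zeta/2\pi i+k_j(\zeta)$ to $w$, with $k_j$ holomorphic at $0$.

Let $L_j$ be the quotient of $L_j^-=\mathbb C^*\times E$ by
$$T(\zeta,w)=\big(\mathbf e(\alpha_j)\zeta,\;w+f_j\log\zeta/2\pi i\big),$$
and let $s^-=\log|\zeta|/\log|\mathbf e(\alpha_j)|$. A substitution shows that
$$\zeta'=\mathbf e(\alpha_j\theta)\zeta,\qquad w'=w-\tfrac12f_j\alpha_j\theta(\theta+1)-\theta k_j(\zeta')$$
identifies the half-collar (1) of $L_j^-$ with the $j$-th end of $U_0$. This map is holomorphic on the leaves and commutes with the action of $E$.

The surface $L_j$ is a primary Kodaira surface. It is a principal $E$-bundle over $C_j=\mathbb C/(\mathbb Z+\alpha_j\mathbb Z)$. Let $a_j,b_j$ be the loops of $C_j$ with periods $1,\alpha_j$. Lifts of these loops have commutator $\pm f_j$ and generate a Heisenberg group $\Gamma_j$. Completing $f_j$ to a basis $(f_j,m_j)$ of $\Lambda$, we get $\pi_1(L_j)=\Gamma_j\times\mathbb Zm_j$. The center of this group is $\Lambda$.

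Let $L_j^+$ be the covering with group $\Gamma_j$. It is a principal $\mathbb C/\mathbb Zf_j$-bundle of degree $\pm1$. So it is the complement of the zero section in a line bundle $N_j\to C_j$ of degree $-1$. We choose the sign of $m_j$ so that translation by $m_j$, which is the deck generator, is multiplication by $\mathbf e(\mu_j)$ with $\mu_j\in\mathbb H$. With $r$ a Hermitian norm on $N_j$, put $s^+=\log r/\log|\mathbf e(\mu_j)|$.

### 2.2. The outer parts

Define positive bases of $H_1(C_j)$, and integers $n_j$, by
$$(c_j,d_j)=(a_j,\,b_j-a_j),\quad n_j=10\quad(j=1,2),\qquad (c_3,d_3)=(b_3,\,-a_3-b_3),\quad n_3=6.$$
Let $\tau_j\in\mathbb H$ be the period of $d_j$ divided by that of $c_j$, and let $q_j=\mathbf e(\tau_j/n_j)$. Let $G\subset SU(2)$ be the binary icosahedral group. Consider the Hopf surface
$$X_j=(\mathbb C^2\setminus\{0\})/(G\times\langle q_j\rangle).$$
The lines whose stabilizer in $G$ has order $n_j$ form a single orbit. Let $\ell$ be one of them. The map $u\mapsto\mathbf e(u/n_j)\in\ell$ identifies $C_j=\mathbb C/(\mathbb Z+\tau_j\mathbb Z)$ with the image of $\ell\setminus\{0\}$. In $\pi_1(X_j)=G\times\mathbb Z$, the loop $c_j$ is an element of $G$ of order $n_j$, and $d_j$ generates $\mathbb Z$.

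Let $\hat X_j$ be the blow-up of $X_j$ at a point $p_j\in C_j$. We still write $C_j$ for the strict transform, and we put $Y_j=\hat X_j\setminus C_j$.

Linear coordinates identify a neighborhood of $C_j$ in $X_j$ with a neighborhood of the zero section in a line bundle of degree $0$. In $\hat X_j$ the same holds with this bundle twisted by $-p_j$. All line bundles of degree $-1$ on $C_j$ are translates of each other, so we may identify the twisted bundle with $N_j$. Then $(x,\theta)\mapsto(\mathbf e(\mu_j\theta)x,\theta)$ identifies the half-collar (1) of $L_j^+$ with the end of the *outer part*
$$U_j=Y_j\times\mathbb R/\mathbb Z.$$

**Lemma 2.** (i) *We have $\pi_1(Y_j)=G\times\mathbb Z$, the loop $f_j$ is null-homotopic in $Y_j$, and $\chi(Y_j)=1$. The group $H_2(Y_j)$ is generated by tori lying in the end.*

(ii) *Every automorphism of $Y_j$ is induced by a scalar $\nu$ with $\nu^{n_j}=1$. It rotates the fibers of $N_j$.*

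*Proof.* (i) The meridian $f_j$ of $C_j$ bounds a disk in the exceptional curve, which gives $\pi_1$. The surface $X_j$ is the product of a circle and a homology sphere. So $\chi(Y_j)=1$, and $H^2(\hat X_j)\to H^2(C_j)$ is bijective. Hence $H_2(Y_j)=H^2(\hat X_j,C_j)$ is a quotient of $H^1(C_j)$.

(ii) An automorphism extends to the normal surface obtained by contracting $C_j$. It therefore extends to $\hat X_j$ and descends to $X_j$. A lift to $\mathbb C^2$ commutes with $q_j^2$, so it is linear. It normalizes $G$, so it lies in $\mathbb C^*G$. Finally, it must fix $p_j$. $\square$

Gluing $U_0,U_1,U_2,U_3$ and the three collars gives a closed manifold $M$ with a foliation $\mathcal F$ by complex surfaces. We call it the *model* with parameters $(\beta,\alpha_1,\alpha_2,\alpha_3)$.

**Theorem A.** *The manifold $M$ is diffeomorphic to $\mathbb S^5$. The smooth foliation $\mathcal F$, together with the classes $a_j,b_j,f_j$, does not depend on the parameters.*

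*Proof.* We first apply van Kampen's theorem. The loops $f_1$ and $f_2$ die in $Y_1$ and $Y_2$, so $\Lambda$ dies. Hence $\pi_1(M)$ is generated by the groups $\pi_1(Y_j)$ and by
$$\pi_1(U_0)/\Lambda=\pi_1(B\times\mathbb S^1)=\langle a_1,a_2,a_3\mid a_1a_2a_3\rangle\times\langle b\rangle.$$
Each $b_j$ maps to $b$. Since $b=c_3$, we have $b^6=1$.

For $j=1,2$ we have $b=c_jd_j$, with $d_j$ central in $\pi_1(Y_j)$. So $c_j^6$ becomes central in the image of the $j$-th copy of $G$. The only non-trivial quotients of $G$ are $G$ and $A_5$, and in both of them $c_j^6$ is a non-central element of order $5$. This copy of $G$ therefore dies. Thus $a_1=a_2=1$, and then $c_3d_3=a_3^{-1}=1$. Now $c_3$ is central in the image of the third copy of $G$, which dies as well. Hence $b=1$ and all $d_j=1$. So $M$ is simply connected.

Next consider the Mayer–Vietoris sequence. The map $\bigoplus_jH_1(L_j)\to\bigoplus_{k=0}^3H_1(U_k)$ is a surjection $\mathbb Z^9\to\mathbb Z^9$, so it is injective. Thus $H_2(M)$ is the cokernel of the corresponding map in degree two.

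The principal $E$-bundle $U_0\to B\times\mathbb S^1$ has Chern number $\pm f_j$ on the $j$-th boundary torus. So its Chern class is an isomorphism $H_2(B\times\mathbb S^1)\to\Lambda$. By the Serre spectral sequence, $H_1(U_0)$ has basis $c_1,c_2,c_3$, and $H_2(U_0)$ is generated by the tori $c_j\cdot\lambda$, obtained by sweeping $c_j$ with a loop $\lambda\in\Lambda$ of $E$. These tori lie in $L_j$, and they bound in $U_j$:

- $c_j\cdot m_j=c_j\times\mathbb S^1$ bounds because $c_j$ bounds in $Y_j$;
- $c_j\cdot f_j$ bounds a hypersurface dual to the generator of $H^1(Y_j)$.

Also, $H_2(L_j)\to H_2(U_j)$ is onto by Lemma 2. Hence $H_2(M)=0$, and $M$ is diffeomorphic to $\mathbb S^5$ by [Sm].

Along a path of parameters, the construction gives a smooth bundle over an interval. The map $(s^+,s^-):L_j\to(\mathbb R/\mathbb Z)^2$ is a submersion. So on the collars we can lift the unit vector field of the interval to a field preserving $t$ and $s^\pm$, hence $\theta$. Extend it to a lift preserving $\theta$ on each $U_k$. Its flow identifies the foliations. $\square$

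From now on we regard the models as complex structures on one foliation $(\mathbb S^5,\mathcal F)$.

## 3. A compactification Lemma

Let $N$ be a line bundle of degree $-1$ on an elliptic curve $C$. Let $(W,J_0)$ be the complement of the zero section, and let $T$ be multiplication by a constant of modulus less than $1$. Note that $H_1(W)=H_1(C)$.

**Compactification Lemma.** *An end modelled on $(W,J_0)$ is biholomorphic to a punctured neighborhood of an elliptic curve $C'$ of self-intersection $-1$ in a smooth surface. The resulting isomorphism $H_1(C)\to H_1(C')$ is induced by a biholomorphism.*

*Proof.* Choose the norm $r$ so that $i\partial\bar\partial\log r$ is the pull-back of a Kähler form on $C$. Then $r^2$ is strictly plurisubharmonic. Fix a $\mathbb C^*$-invariant Hermitian metric on $W$.

The structures $J_n=(T^n)^*J$ converge to $J_0$ on $\{r\le1\}$, uniformly with all derivatives. We average the metric to make it $J_n$-Hermitian, and we put $\|a\|_\delta^2=\int|a|^2r^{-2\delta}$. Adjoints refer to this norm. Throughout, $n$ is large and the constants $A$ do not depend on $n$.

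*Step 1: an estimate.* Let $\delta\notin\mathbb Z$. Let $\iota$ be contraction with the conjugate of the Euler field, and let $\mathcal L=\bar\partial\iota+\iota\bar\partial$. In invariant frames, $\mathcal L$ is the operator $\bar\zeta\,\partial/\partial\bar\zeta$ along the fibers $\mathbb C^*$. Fourier transform on these cylinders turns it into multiplication by $(\delta-k+i\xi)/2$, with $k\in\mathbb Z$ and $\xi\in\mathbb R$. So $Q=\iota\mathcal L^{-1}$ is bounded for $\|\cdot\|_\delta$ on $W$, and
$$a=\bar\partial Qa+Q\bar\partial a.$$
Pairing with $a$ gives $\|a\|_\delta\le A(\|\bar\partial a\|_\delta+\|\bar\partial^*a\|_\delta)$ for compactly supported $(0,k)$-forms. By ellipticity, the right side also bounds $\|\nabla a\|_\delta$. The estimate therefore persists for $J_n$. Using cut-offs, we get
$$\|a\|_{\delta,\{r<1/4\}}+\|\nabla a\|_{\delta,\{r<1/4\}}\le A\big(\|\bar\partial_na\|_\delta+\|\bar\partial_n^*a\|_\delta+\|a\|_{\delta,\{1/4<r<1/2\}}\big)\tag2$$
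for every form of finite norm on $\{r<1/2\}$. The same proof works with coefficients in a flat bundle pulled back from $C$.

*Step 2: the $\bar\partial$-equation.* Assume also $\delta>0$, and let $W_1=\{r<1\}$. We claim that a $\bar\partial_n$-closed $(0,1)$-form $a$ of finite norm on $W_1$ is equal to $\bar\partial_nu$, with $\|u\|_\delta\le A\|a\|_\delta$.

We first find a solution of finite norm for $J_0$. Let $\chi(r)$ be $1$ near $0$ and vanish for $r\ge1/2$. The form
$$a'=a-\bar\partial Q(\chi a)=(1-\chi)a+Q(\bar\partial\chi\wedge a)$$
has finite norm, and $\iota a'=0$ near $r=0$. So $|a'|_{i\partial\bar\partial\psi}\le A|a'|$, where $\psi=2\delta\log r+r^2$.

We use the following case of [De, Theorem 4.1]. On a surface admitting a complete Kähler metric, let $\psi$ be smooth and strictly plurisubharmonic. Then a $\bar\partial$-closed $(2,1)$-form which is $L^2$ for the metric $i\partial\bar\partial\psi$ and the weight $e^{-\psi}$ is $\bar\partial$ of an $L^2$ form. Here $W_1$ has the complete Kähler metric $-i\partial\bar\partial\log(-\log r)$, and an invariant nowhere vanishing holomorphic $2$-form. So $a'$ has a primitive of finite norm, and so does $a$.

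By the usual duality argument, the claim follows from the inequality
$$\|a\|_\delta\le A(\|\bar\partial_na\|_\delta+\|\bar\partial_n^*a\|_\delta)$$
for $(0,1)$-forms in the domains of $\bar\partial_n$ and of its Hilbert adjoint on $W_1$. Suppose this fails. Along a subsequence there are forms $a_n$ of norm $1$ for which both terms on the right tend to $0$.

The boundary $\{r=1\}$ is strictly pseudoconvex, uniformly in $n$. So Kohn's subelliptic estimate [F-K, Chapter 2] bounds $a_n$ in $H^{1/2}$ on each set $\{r>\epsilon\}$. A subsequence converges in $L^2$ on these sets to a form $a$ of finite norm, and $a\ne0$ by (2). This limit is $\bar\partial$-closed. It is orthogonal to $\bar\partial u$ for all $u$ which are smooth up to $r=1$ and vanish near $r=0$. Such $u$ are dense in the domain of $\bar\partial$. Since $a$ is exact, $a=0$, a contradiction.

*Step 3: an equation for the end.* The homogeneous holomorphic functions on $W$ are generated by functions $x,y,z$ of weights $1,2,3$. The map $F=(x,y,z)$ identifies $W$ with $\{P=0\}\setminus\{0\}$, where
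$$P=z^2-y^3-g_2x^4y-g_3x^6.$$
Apply Step 2 to $\bar\partial_nx$, $\bar\partial_ny$ and $\bar\partial_nz$, with $\delta=0.9$, $1.8$ and $2.7$. We obtain $J_n$-holomorphic maps $F_n=(x_n,y_n,z_n)$ converging locally to $F$. By interior estimates, on $\{r\le1/2\}$,
$$|x_n|\le Ar^{0.9},\qquad|y_n|\le Ar^{1.8},\qquad|z_n|\le Ar^{2.7}.\tag3$$

The map $(x,y):W\to\mathbb C^2\setminus\{0\}$ is a branched double covering. Let $\mathbb B$ be a small ball around $0$. Let $\kappa_n$ be the restriction of $(x_n,y_n)$ to the part of $\{r<1/2\}$ lying over $\mathbb B$. Its fibers are discrete, since $r^2$ would attain a maximum on any curve contained in a fiber. By (3) it is proper over $\mathbb B\setminus\{0\}$, and the preimages of a given non-zero point stay in a compact set independent of $n$. So $\kappa_n$ has degree two there, and $z_n$ separates its generic fibers.

Hence $P_n(F_n)=0$, where $P_n$ is monic and quadratic in $z$. Its coefficients are bounded holomorphic functions of $(x,y)$, so they extend to $\mathbb B$. By Montel's theorem, $P_n\to P$.

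We show that $P_n$ has no monomial of weight less than $6$. Otherwise, along a subsequence, its lowest weight is a fixed $k\le5$. Let $R_n$ be the part of weight $k$, rescaled to have norm $1$. By (3) and $P_n(F_n)=0$, we have $R_n(F_n)=O(r^{0.9(k+1)})$. So this holomorphic function has finite norm for $\delta=k+1/4$. By (2), these norms are bounded. In the limit we get a non-zero homogeneous function of weight $k$ with finite norm for $\delta=k+1/4$. This is impossible.

*Step 4: the filling.* The part of weight $6$ of $P_n$ tends to $P$. So it defines a smooth elliptic curve $C'_n\subset\mathbb P(1,2,3)$ close to $C$. Thus $V_n=\{P_n=0\}$ has an isolated singularity at $0$. The weighted blow-up resolves it, with exceptional curve $C'_n$ of self-intersection $-1$.

Over a small connected punctured neighborhood of $0$ in $V_n$, the map $F_n$ is finite of degree one. It is therefore a biholomorphism there, and the preimage of this neighborhood is connected. The preimage contains all points near $r=0$ except the zeros of $\kappa_n$. An isolated zero of $\kappa_n$ would give a second, relatively compact, component. So there is no zero, and the resolution of $V_n$ fills in the end.

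A normal one-point filling is unique, and $T$ acts trivially on $H_1(W)$. So the curves $C'_n$, marked by $H_1(W)$, are all isomorphic. The hypersurfaces $u^{-6}P_n(ux,u^2y,u^3z)=0$, for $0\le u\le1$, are uniformly close to $\{P=0\}$ and have the same exceptional curve. Since $F_n\to F$, the marking of $C'_n$ is thus the one obtained from $C$ by continuity. Letting $n\to\infty$ proves the last assertion. $\square$

## 4. A fibration Lemma

Let $Y$ be a complex surface diffeomorphic to $B\times\mathbb T^2$, and let $\Lambda$ be the center of $\pi_1(Y)$. Assume that the $j$-th end is modelled on $\mathbb C^*\times E_j$, where $E_j$ is an elliptic curve with $\pi_1(E_j)=\Lambda$. Assume that $T$ acts trivially on $\Lambda$ and covers $\zeta\mapsto\lambda_j\zeta$, with $|\lambda_j|<1$. Changing $s$ by a bounded function, we take $s=\log|\zeta|/\log|\lambda_j|$.

**Fibration Lemma.** (i) *The curves $E_j$, marked by $\Lambda$, are all isomorphic to one curve $E$, and $Y$ is biholomorphic to $B\times E$.*

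(ii) *For small $\delta>0$, the pluriharmonic functions which are $O(e^{2\delta s})$ are the linear combinations of $1$, $\log|z|$ and $\log|1-z|$. These functions are $O(e^{\delta s})$.*

*Proof.* Choose a Hermitian metric asymptotic to a $T$-invariant one on each end. Let $Y_R$ be the complement of the three sets $\{s>R\}$.

*Step 1: exact forms of slow growth.* Let $\eta=d\gamma$ be self-dual or anti-self-dual. By Stokes' formula,
$$I(R):=\int_{Y_R}|\eta|^2=\pm\int_{s=R}\gamma\wedge\eta.$$
On the right we may replace $\gamma$ by the smallest primitive of $\eta$ on $\{s=R\}$. These level sets are uniformly bi-Lipschitz to a fixed manifold. Hence $cI(R)\le I'(R)$ for large $R$, where $c>0$ depends only on the models. Fix $\delta>0$ with $4\delta<c$ and $3\delta<-\log|\lambda_j|$ for all $j$. Then $\eta=O(e^{2\delta s})$ implies $\eta=0$.

*Step 2: three pluriharmonic functions.* Let $\Delta u$ be the trace of $dd^cu$. This operator satisfies the maximum principle, and uniform Harnack and Schauder estimates. Since $s$ is pluriharmonic on the models, $\Delta s\to0$. So $\Delta e^{\pm\delta s}>0$ for $s\ge s_0$.

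Fix $j$. Solve $\Delta u_R=0$ on $Y_R$, with value $1$ on the $j$-th boundary component and $0$ on the others. Rescale by an increasing affine map so that $u_R$ has minimum $0$ and maximum $1$ on $Y_{s_0+1}$. Put $w=u_R$ on the $j$-th end and $w=1-u_R$ on the other ends. Then $w\ge0$. On each end, for $s_0\le s\le R'\le R$, the maximum principle gives
$$w\ \ge\ \frac{e^{\delta s}-e^{\delta s_0}}{e^{\delta R'}-e^{\delta s_0}}\ \min_{s=R'}w.$$
Take $s=s_0+1$ and apply Harnack's inequality on $\{s=R'\}$. We get $|u_R|\le Ae^{\delta s}$ on $Y_{R-1}$.

A subsequence converges to a non-constant solution $v_j=O(e^{\delta s})$. It is non-negative on the $j$-th end and at most $1$ elsewhere. Its supremum $M_j\in(1,\infty]$ is therefore approached only in the $j$-th end. Apply Harnack's inequality to $M_j-v_j$, or to $v_j$ if $M_j=\infty$. It shows that $v_j\to M_j$ uniformly on a sequence of level sets of $s$. By the minimum principle, $v_j\to M_j$ in the whole end. In particular, *a set on which $v_1,v_2,v_3$ are constant is relatively compact.*

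The form $dd^cv_j$ is exact and anti-self-dual, so it vanishes by Step 1. The form $\operatorname{Im}(\partial v_j\wedge\partial v_k)$ is self-dual, and it is a constant multiple of $d(v_jd^cv_k-v_kd^cv_j)$. So $\partial v_j\wedge\partial v_k=0$ as well.

*Step 3: the fibration.* Two of the $v_j$, say $v$ and $v'$, are independent modulo constants. Otherwise two of them would approach their suprema in the same end. Let $g=\partial v/\partial v'$. If this is a constant $c$, then $c$ is not real, and we replace $g$ by the holomorphic function $v-\bar cv'$. In both cases $g$ is a non-constant meromorphic function with $dg\wedge\partial v_j=0$ for all $j$.

So the $v_j$ are constant on the components of the level curves of $g$. It follows that $g$ has no point of indeterminacy, and that the connected components of its fibers are compact. Stein factorization [Ca] gives a proper holomorphic map $\pi:Y\to B'$ with connected fibers, onto an open Riemann surface.

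The intersection form of $Y$ vanishes, so there are no exceptional curves. The image in $\pi_1(Y)=F_2\times\Lambda$ of the group of a generic fiber is a finitely generated normal subgroup. The quotient is the orbifold group of $B'$. It is a free product of cyclic groups, and it surjects onto $F_2$ because $B'$ has three ends. So the quotient has trivial center, and the subgroup contains $\Lambda$. Since $F_2$ is Hopfian, the subgroup equals $\Lambda$ and the orbifold group is $F_2$. In particular there are no multiple fibers, and $B'$ is a pair of pants.

The group $H_2(Y)$ is generated by classes in the ends, where the canonical bundle is topologically trivial. By adjunction the generic fiber is elliptic. Its fundamental group maps onto $\Lambda$, so it injects. There are therefore no singular fibers, because a non-multiple singular fiber in Kodaira's list has cyclic fundamental group. As $\Lambda$ is central, the monodromy is trivial.

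*Step 4: the ends.* Let $u$ be pluriharmonic on $Y$. Suppose that on the $j$-th end $du$ is $O(e^{2\delta s})$ but not $O(e^{-2\delta s})$. Let $S(n)$ be the maximum of $|du|$ on $\{n\le s\le n+1\}$. Choose $N_k\to\infty$ with $S(N_k)\ge e^{-2\delta N_k}$, and let $n_k$ maximize $S(n)e^{-3\delta|n-N_k|}$. Then $n_k\to\infty$, and $S(n_k+m)\le e^{3\delta|m|}S(n_k)$.

A subsequence of $(T^{n_k})^*du/S(n_k)$ therefore converges to the differential of a non-constant pluriharmonic function on $\mathbb C^*\times E_j$, of growth $O(e^{3\delta|s|})$. By the choice of $\delta$, this function is affine in $s$. Thus
$$(T^{n_k})^*du/S(n_k)\longrightarrow c'\,ds,\qquad c'\ne0.\tag4$$
The function $u$ is pulled back from $B'$. So $d^cu$ has no periods on $\Lambda$, and its period around the $j$-th end is unchanged by $T$. By (4), *this period is non-zero*, and $S(n_k)$ has a positive limit. In particular *$u$ has no finite limit in this end*.

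This applies to $v_j$. Indeed, if $M_j$ is finite, the maximum principle gives $M_j-v_j\ge A^{-1}e^{-\delta s}$, so $dv_j$ is not $O(e^{-2\delta s})$. We conclude that $M_j=\infty$. An annular end on which a harmonic function tends to infinity is a puncture. Hence $B'=B$.

The period map of $\pi$ goes from $B$ to a half-plane, so it is constant. Thus $\pi$ is a principal $E$-bundle, and it is trivial because $B$ is open.

On the product of a small disk with $E_j$, the forms $(T^{n_k})^*\partial v_j$ have primitives converging to a non-zero multiple of $\log\zeta$. Their level curves are fibers of $\pi$, and they converge smoothly to copies of $E_j$. So $E=E_j$ as marked curves. This proves (i).

Each $v_j$ is bounded on one side near each puncture. So $1,v_1,v_2,v_3$ span the same space as $1,\log|z|,\log|1-z|$. Given a pluriharmonic $u=O(e^{2\delta s})$, subtract an element of this space so that $d^cu$ has no periods. By the above, $du=O(e^{-2\delta s})$ in every end. Then $u$ is bounded, hence constant. This proves (ii). $\square$

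## 5. The set of complex structures of $\mathcal F$

Let $J$ be any complex structure on $(\mathbb S^5,\mathcal F)$. By the classification of surfaces, a complex surface diffeomorphic to a primary Kodaira surface is again one (see the proof of [M-V2, Lemma 1]). So $(L_j,J)$ is a principal elliptic bundle over an elliptic curve, and its fiber carries the center $\Lambda$ of $\pi_1(L_j)$.

Let $\alpha_j(J)$ be the ratio of the periods of $b_j$ and $a_j$ on the base. Let $\beta_j(J)$ be the ratio of the periods of $f_2$ and $f_1$ on the fiber.

**Theorem B (Rigidity Theorem).** (i) *The three numbers $\beta_j(J)$ have a common value $\beta(J)$, and*
$$\Pi(J)=(\beta,\alpha_1,\alpha_2,\alpha_3)(J)\in\mathbb H^4\sqcup\overline{\mathbb H}^4.$$

(ii) *Two complex structures $J$ and $J'$ are related by a marked piecewise equivalence if and only if $\Pi(J)=\Pi(J')$.*

*Proof.* *Step 1: the compact leaves.* The covering $(L_j^-,J)$ is a principal elliptic bundle over $\mathbb C^*$, hence a product. So the Fibration Lemma applies to each leaf of $U_0$, and the $\beta_j$ are equal.

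As in 2.1, $(L_j^+,J)$ is the complement of the zero section in a line bundle of degree $-1$. The map $T$ is multiplication by a constant of modulus different from $1$. Suppose the modulus is greater than $1$. Far out in a leaf of $U_j$, deform $J$ to $J_0$ through almost complex structures, and add the section at infinity, which has self-intersection $+1$. By Lemma 2 and additivity of the signature, we get a closed almost complex $4$-manifold with $\chi=\sigma=1$. This is impossible, since $\chi+\sigma$ must be divisible by $4$.

So the modulus is less than $1$, as it is for the models. Changing the sign of $\operatorname{Im}\alpha_j$ changes the sign of the degree of the $\mathbb C/\mathbb Zf_j$-bundle. Changing the sign of $\operatorname{Im}\beta$ changes the sign of $\operatorname{Im}(m_j/f_j)$. Either change alone would make the modulus greater than $1$. Hence $\operatorname{Im}\alpha_j\cdot\operatorname{Im}\beta>0$, which proves (i).

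Marked equivalences preserve $\Pi$, and replacing $J$ by $-J$ conjugates it. So we assume $\Pi(J)\in\mathbb H^4$. It remains to construct an equivalence between $J$ and the model with these parameters.

The marked base curves of $L_j$ agree, and any two line bundles of degree $-1$ differ by a translation. This gives an isomorphism between the two principal bundles $L_j^+$ which is the identity on $H_1$. It commutes with $T$, since $m_j/f_j$ is determined by $\beta$. An automorphism of $\Gamma_j$ which is trivial on $H_1$ is inner. As $L_j$ is aspherical, we obtain a biholomorphism of $L_j$ homotopic to the identity.

*Step 2: the central part.* Each leaf of $U_0$ has a unique fibration $z$ onto $B$ sending the three ends to $0,1,\infty$. We show that $z$ is smooth in $\theta$.

Consider $dd^c$ as an operator from $H^2$ to $L^2$, with norms weighted by $e^{-2\delta s}$. Its symbol is injective. On $\mathbb C^*\times E$ there is no non-zero complex-valued solution of $dd^cu=0$ with $u\circ T=\mu u$ and $|\mu|=e^{2\delta}$. The Fourier–Laplace transform in the deck group (as in [Ta, §3]) therefore gives $\|u\|_{H^2}\le A\|dd^cu\|$ on $\mathbb C^*\times E$. This estimate persists far out in the ends of a leaf, so the operator has closed range.

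By 1.2 the operator is smooth in $\theta$. By the Fibration Lemma its kernel is spanned by $1,\log|z|,\log|1-z|$. The last two functions are determined up to constants by the periods of $d^c$. By Lemma 1 and elliptic regularity, their leafwise differentials are smooth on $U_0$. Hence so is $z/(z-1)=\partial\log|1-z|/\partial\log|z|$.

Thus $(U_0,J)\to B\times\mathbb S^1$ is a smooth principal $E$-bundle, holomorphic for fixed $\theta$. The structure $J$ and the model give the same orientations to the leaves and to the fibers, because they do so on $L_j$. The Chern class is read from the commutators in the three ends, so the two Chern classes agree.

The difference of the two bundles therefore has a smooth section. We make it holomorphic in $z$ by solving a $\bar\partial$-equation on $B$ with the smooth parameter $\theta\in\mathbb S^1$. This is possible by the usual Runge argument. Hence $(U_0,J)$ is isomorphic to the model over $\mathbb S^1$.

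*Step 3: the outer leaves.* We drop the index $j$. By the Compactification Lemma, a leaf of the outer part is $S\setminus C$. Here $S$ is a compact surface, and $C$ is an elliptic curve with $C^2=-1$ and marked period $\tau$.

By Lemma 2, $\pi_1(S)=G\times\mathbb Z$ and $\chi(S)=1$. So $b_1=b_2=1$, and the intersection form is negative. Hence $h^{0,1}=1$ and $p_g=0$ [B-H-P-V, IV.2].

Let $S'$ be the covering with fundamental group $\mathbb Z$. It also has $h^{0,1}=1$. The preimage $D$ of $C$ consists of $120/n\ge12$ disjoint elliptic curves. The exact sequence
$$H^1(\mathcal O_{S'})\to H^1(\mathcal O_D)\to H^2(\mathcal O_{S'}(-D))$$
and Serre duality give $h^0(K_{S'}+D)\ge11$. So $S'$ and $S$ have algebraic dimension one, and $S$ is elliptic. Its relatively minimal model $S_0$ has $c_2=12\chi(\mathcal O)=0$. Thus $S$ is the blow-up of $S_0$ at one point, and $b_2(S_0)=0$.

We now use a theorem of Kodaira ([Ko]; see [B-H-P-V, V.18]). A compact surface with $b_2=0$, whose fundamental group contains $\mathbb Z$ with finite index, is covered by $\mathbb C^2\setminus\{0\}$, and some deck transformation is a contraction.

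The deck transformations of $S_0$ extend to $0$. The finite group $G$ acts faithfully, hence irreducibly, on the tangent space at $0$. So the linear part of the central element $d$ is scalar. One of $d^{\pm1}$ is a contraction. It has no resonances, so it is globally linearizable by Poincaré's theorem. The group $G$ commutes with it, so it is linear too, and we may assume it is in standard position.

The curves of $S_0$ are the images of lines. So $C$ is the strict transform of the image of a line $\ell$, and the blown-up point lies on this image. The stabilizer of $\ell$ is the image of $\pi_1(C)$, so its stabilizer in $G$ has order $n$. The loop around $0$ in $\ell$ is $\pm nc$. Therefore $d$ acts by $\mathbf e(\pm\tau/n)=q^{\pm1}$. Thus $S_0=X$. Since scalars act transitively on $C$, the leaf is biholomorphic to $Y$.

*Step 4: the outer parts.* By Step 3, each leaf has a developing map to $\mathbb C^2$. Its holonomy is one of four representations $\rho$ of $G\times\mathbb Z$, each with image $G\times\langle q\rangle$. Indeed, $G$ has two faithful representations of dimension two, and $\rho(d)=q^{\pm1}$.

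Let $V_\rho$ be the associated flat bundle. A holomorphic section of $V_\rho$ on a leaf extends across $C$, because its polar Laurent coefficients are sections of sums of line bundles of negative degree. It therefore comes from an equivariant entire map $\mathbb C^2\to\mathbb C^2$. Equivariance under $d$ makes this map linear or zero. By Schur's lemma, the space of sections has dimension one if $\rho$ is the holonomy, and is zero otherwise.

These sections grow at most like a fixed power of $1/r$. Indeed, the level sets of $r$ are uniformly strictly pseudoconvex. So through each point $x$ far out in the end there is a holomorphic disk of bounded diameter with boundary in $\{(1+\epsilon)r(x)\le r\le2r(x)\}$, where $\epsilon>0$ is fixed. Apply the maximum principle in a flat frame on these disks, and iterate.

So, for a fixed non-integer $\delta\ll0$, the sections form the kernel of $\bar\partial$ on the weighted space $H^1$. By (2), this operator has closed range. Being injective with closed range is an open condition. Hence the set of $\theta$ with a given holonomy is closed. There are four such sets and they are disjoint, so the holonomy is constant. By Lemma 1, the developing maps can be chosen smooth in $\theta\in\mathbb R$.

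Their Jacobians vanish simply along the exceptional curves, so the blown-up point is smooth in $\theta$. After multiplying by a smooth scalar function, we may assume that this point is always $p$. The resulting biholomorphisms onto $Y$ are smooth in $\theta$ away from the exceptional curves, hence everywhere by Cauchy's formula.

The group $\operatorname{Aut}Y$ is finite by Lemma 2. So the outer part is the mapping torus of one automorphism, induced by a root of unity $\nu$. Let $g\in G$ act on $\ell$ by $\nu$. The lift $\nu g^{-1}$ fixes $\ell$ pointwise. So the end of the mapping torus has group $\Gamma\times\mathbb Z$, and the generator of the second factor acts on $G$ by conjugation by $g^{\pm1}$.

But the outer part is smoothly $Y\times\mathbb S^1$, and there the center of the group of the end is central in the whole group. Hence $g=\pm1$, and the automorphism is the identity. The outer part is therefore isomorphic to the model over $\mathbb S^1$.

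The maps of Steps 1, 2 and 4 together form a marked piecewise equivalence. $\square$

## 6. The moduli space of $\mathcal F$

Following [M-V2], a *deformation family* over a complex manifold $S$ is a complex structure on the foliation of $\mathbb S^5\times S$ with leaves $L\times S$, such that the projection to $S$ is holomorphic on the leaves. We keep the smooth trivialization as part of the data.

**Theorem C.** (i) *The map $\Pi:\mathcal M(\mathbb S^5,\mathcal F)\to\mathbb H^4\sqcup\overline{\mathbb H}^4$ is a bijection.*

(ii) *The period map of every deformation family is holomorphic, and every point has a neighborhood carrying a family whose period map is the identity. So $\mathbb H^4\sqcup\overline{\mathbb H}^4$ is a coarse moduli space.*

*Proof.* Theorem B gives injectivity. The models and their conjugates give surjectivity.

In a deformation family, each $L_j\times S$ is a holomorphic family of primary Kodaira surfaces. On these surfaces the spaces of holomorphic $1$-forms and of holomorphic vector fields have dimension one. By Grauert's theorem they have local generators which are holomorphic in the parameter. The numbers $\alpha_j$ and $\beta$ are ratios of periods of these generators, so they are holomorphic.

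Conversely, over a small polydisk of parameters, the surfaces and the gluing maps of Section 2 can be chosen holomorphic in the parameters, for fixed $\theta$. The end of the proof of Theorem A, applied along rays, gives the smooth trivialization. $\square$

**Remark.** An unmarked leafwise equivalence preserves each period up to $GL_2(\mathbb Z)$. So forgetting the marking, or the smoothness, identifies each point with at most countably many others.

## 7. Two infinite-dimensional families

Let $\mathcal F_{\mathbb C}$ be the foliation of $Z$ constructed in [M-V1]. The leaves of its exterior part are parametrized by a circle.

**Theorem D.** (i) *There is an open arc of this circle with the following property. For each compact subset $K$ of the arc, $\mathcal F_{\mathbb C}$ has a complex structure $J_K$ with the original compact leaves, for which an exterior leaf contains a compact curve if and only if it belongs to $K$. In particular, no two of the $J_K$ are leafwise equivalent.*

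(ii) *Each class in $\mathcal M(\mathbb S^5,\mathcal F)$ contains a family of structures, indexed by $C^\infty(\mathbb S^1,\mathbb R)/\mathbb R$, no two of which are strongly equivalent.*

Sets $K$ with $k$ points give $k$-parameter families for every $k$. So (i) contradicts Theorems B(ii), C and D(i) of [M-V2].

*Proof.* (i) We use the description in [M-V2, 1.3]. Let $P=z_1^3+z_2^3+z_3^3$ and $\omega=\mathbf e(1/3)$. The exterior part, together with a neighborhood of its boundary leaf, is the quotient of
$$\{(z,t)\mid z\ne0,\ P(z)=\phi(t)\}\qquad\text{by}\qquad(z,t)\mapsto(\lambda\omega z,h(t)).$$
Here $0<\lambda<1$, the function $\phi$ vanishes exactly for $t\le0$, and $\phi\circ h=\lambda^3\phi$. Near $0$ we have $1/h(t)=1/t-3\log\lambda$. Our arc is the interior of a fundamental interval $I\subset(0,\infty)$ of $h$.

The affine cubic
$$P(z)-3c^2(z_1+z_2+z_3)=1$$
is smooth for $0\le c<c_0=6^{-1/3}$. For $c=c_0$ it has one ordinary double point, at $z_1=z_2=z_3=-c_0$. The derivative of the equation in $c$ is non-zero there. After the base change $c=c_0-\eta^2$, Atiyah's small resolution [At] gives a smooth family. Its fiber at $\eta=0$ contains a rational curve.

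Choose a smooth function $\eta:I\to[0,\sqrt{c_0}]$ with zero set $K$, equal to $\sqrt{c_0}$ near $\partial I$. On $I$, put $\varepsilon=-3(c_0-\eta^2)^2\phi^{2/3}$. Extend it by
$$\varepsilon\circ h=\lambda^2\omega^{-1}\varepsilon\quad(t>0),\qquad\varepsilon=0\quad(t\le0).$$
As a function of $1/t$, $\varepsilon$ decays exponentially with all its derivatives. So it is smooth, and flat at $0$. The hypersurface
$$P(z)+\varepsilon(t)(z_1+z_2+z_3)=\phi(t)$$
is invariant under the same transformation. Resolve its nodes over $I$ by pulling back Atiyah's family by $\eta$, and elsewhere by equivariance. The quotient is a smooth foliation by complex surfaces, unchanged for $t\le0$. Its exterior leaves outside $K$ are smooth affine surfaces, and those in $K$ contain a rational curve.

It remains to see that the smooth foliation is unchanged. Deform $\eta$ linearly to the constant $\sqrt{c_0}$. This gives a smooth family of compact foliated manifolds over an interval. Near the boundary leaf, lift the unit vector field of the interval by the shortest vector of $\mathbb C^3$ which preserves the equation. This lift is invariant, preserves $t$, and is trivial for $t\le0$. Extend it by a partition of unity to a lift preserving $t$. Its flow is the required foliated diffeomorphism.

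(ii) Up to conjugation, the class contains a model $J$. Let $\chi(r)$ be a cut-off on $N_1$, equal to $1$ near the zero section and with small support. For $a\in C^\infty(\mathbb S^1,\mathbb R)$, define a diffeomorphism of $U_1$ by
$$R_a(y,\theta)=\big(\mathbf e(\chi(r)a(\theta))\,y,\ \theta\big).$$
The structure $R_a^*J$ equals $J$ near $L_1$. So it extends to a smooth structure $J_a$ on $\mathbb S^5$, in the same marked piecewise class.

Let $\Psi$ be a strong equivalence from $J_a$ to $J_{a'}$. Then $R_{a'}\Psi R_a^{-1}$ is a continuous family of automorphisms of $Y_1$. By Lemma 2 it is constant, and it rotates the fibers of $N_1$. So, near $L_1$ and in the coordinates (1),
$$\Psi(x,\theta)=\big(\nu\,\mathbf e(a(\theta)-a'(\theta))\,x,\ \theta\big)$$
for a constant $\nu$. As $t\to0$, the parameter $\theta$ runs around the circle infinitely often. Continuity of $\Psi$ along $L_1$ forces $a-a'$ to be constant. $\square$

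## 8. Concluding remarks

The two infinite families of Section 7 are of different kinds. On $Z$, the biholomorphism type of the leaves varies freely from one leaf to the next. On $(\mathbb S^5,\mathcal F)$, the compact leaves and the four open parts are fixed by the periods, and only their gluing varies.

We have not decided whether some other foliation of $\mathbb S^5$ has a non-empty finite-dimensional set $\mathcal C$ of strong classes. Theorem D(ii) suggests that gluing along compact leaves with flat holonomy will not produce one. We also do not know whether the dimension four can be lowered, and in particular whether $\mathcal M$ can consist of a single pair of conjugate points.
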